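\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand\pmod[1]{\;(\operatorname{mod}#1)}
\newcommand\ord{\operatorname{ord}}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cV{\mathcal V}

\begin{document}

\title[Supercongruences from algebraic cycles]{Ramanujan-type supercongruences\\ from algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that algebraic cycles on the fibres of a maximally degenerating
family give both series for $1/\pi^m$ and supercongruences for their partial
sums, with a modulus determined by Hodge theory. The family need not be
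hypergeometric or modular. We apply this to Ramanujan--Sato series and prove
the two conjectures of Zudilin in which the modulus falls short of $p^{2m+1}$.
\end{abstract}

\maketitle

\section{Introduction}

In what follows $p$ is a prime, and `almost all' means `all but finitely many'.
L.~Van Hamme \cite{VH} noticed that some of Ramanujan's series for $1/\pi$
satisfy congruences modulo $p^3$ when truncated. W.~Zudilin \cite{Z1} found
similar behaviour in a long list of series for $1/\pi^m$, proved three cases,
and asked for a general theory. In his hypergeometric examples the modulus is
$p^{2m+1}$. Two of his other examples break this rule. They involve
$$
A_n=\sum_{k=0}^n\binom nk^4,\qquad
B_n=\binom{2n}n^2\sum_{k=0}^n\binom{2k}k^2\binom{2n-2k}{n-k}^2
$$
and the formulas
\begin{align}
\sum_{n=0}^\infty A_n\frac{4n+1}{36^n}&=\frac{18}{\pi\sqrt{15}},\label{Aa}\\
\sum_{n=0}^\infty B_n\frac{(6n+1)^2}{2^{10n}}&=\frac{32}{\pi^2},\label{Ba}
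\end{align}
the first due to Y.~Yang, the second found experimentally by J.~Guillera
(see \cite{Z2}). The conjectured analogues are
\begin{align}
\sum_{n=0}^{p-1}A_n\frac{4n+1}{36^n}
&\equiv\biggl(\frac{-15}p\biggr)p\pmod{p^2}\quad\text{for $p>3$},\label{Ab}\\
\sum_{n=0}^{p-1}B_n\frac{(6n+1)^2}{2^{10n}}
&\equiv p^2\pmod{p^3}\quad\text{for $p>2$}.\label{Bb}
\end{align}

The general results in the literature concern $1/\pi$ and rest on elliptic
curves. Chisholm, Deines, Long, Nebe and Swisher \cite{CDLNS} treat
hypergeometric series modulo $p^2$; see also \cite{BRSTT}. F.~Beukers \cite{Bk}
reaches $p^3$ for a class of modular series, at primes that split in the field
of complex multiplication (CM). His class does not contain \eqref{Aa}. Other
cases have been settled one at a time, for instance in \cite{Liu}. For higher
powers of $\pi$ there is a heuristic derivation \cite{Gu}, and there is evidence
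\cite{DPVZ} that the formulas for $1/\pi^2$ reflect Tate summands in motives.

We prove that an algebraic cycle is all one needs. Let
$X\to U=\PP^1\setminus\Sigma$ be a smooth projective family over $\Q$ of
relative dimension $w=2m>0$, with $0,\infty\in\Sigma$. The operator
$\theta=t\,d/dt$ acts on $H^w_{\rm dR}(X/U)$. By a \emph{vanishing torus} we
mean a morphism
$$
\iota\colon\operatorname{Spec}\Q[[u_0,\dots,u_w]][1/u_0\dotsb u_w]\to X,
\qquad \iota^*t=u_0\dotsb u_w,
$$
given by algebraic power series. If $\iota^*\eta$ is represented by
$h\,d\log u_1\dotsb d\log u_w$, the diagonal $\sum h_{n,\dots,n}t^n$ is
$(2\pi i)^{-w}$ times the integral of $\eta$ over a real torus. This is the
usual source of binomial sums. Fix a rational linear combination $\gamma$ of
such diagonal maps, and let $H$ be the orthogonal complement of $\ker\gamma$
for the cup product $\langle\ ,\ \rangle$. It is a direct summand on which
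$\gamma$ is injective (Lemma~\ref{l1}). Write $F^j$ for its Hodge filtration.

For a section $\eta$ of $H$ and a local parameter $x$ at $s\in\PP^1$, let
$\ord_s\eta$ be the least $\rho$ such that a term $x^\rho\log^kx$ occurs in a
period of $\eta$. Let $\cV$ be the bundle on $\PP^1$ of sections with
$\ord_s>0$ at $s=0,\infty$ and $\ord_s>-1$ elsewhere, and put
$$
\cF_j=\sum_{i=0}^j\theta^i(\cV\cap F^{w-j+i}).
$$
Let $e\ge0$ be any integer such that
\begin{equation}
H^0(\PP^1,\cF_j)=0\quad\text{for $j<e$}.\label{e}
\end{equation}
Congruences are taken in the ring $W$ of Witt vectors of
$\overline{\mathbb F}_p$, with Frobenius automorphism $\sigma$, after any
embedding of the relevant number field in $W[1/p]$.

\begin{theorem}\label{t1}
Let $K$ be a number field, $z\in U(K)$, and $\xi$ a section of $H$ over $U_K$
with $\ord_0\xi>-1$. Suppose that $\xi(z)\ne0$ is the component in $H$ of the
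class of an algebraic cycle on $X_z$ with rational coefficients. Write
$\gamma(\xi)=\sum c_nt^n$ and $S(N)=\sum_{n<N}c_nz^n$.

{\rm(a)} If $z$ lies in the open disc of convergence, then
$\sum c_nz^n\in(2\pi i)^{-m}\Q$.

{\rm(b)} If $t\xi$ is a global section of $\cF_m(\infty)$, then for almost all
$p$ and all $N\ge1$,
\begin{equation}
S(pN)\equiv p^mS(N)^\sigma\pmod{(pN)^e}.\label{main}
\end{equation}

{\rm(c)} In all cases, for every $r\ge1$ there are $\nu_1,\dots,\nu_J\in\Q$ with
$\sum\nu_Nz^{-N}S(N)\ne0$ such that, for almost all $p$,
$$
\sum_{N=1}^J\nu_N(z^\sigma)^{-N}S(pN)
\equiv p^m\biggl(\sum_{N=1}^J\nu_Nz^{-N}S(N)\biggr)^{\!\sigma}\pmod{p^r}.
$$
\end{theorem}

A series with rational terms and sum $\sqrt d/(\pi i)^m$ takes the form (a)
after division by $\sqrt d$. Then $\sigma$ produces the Legendre symbol
$\bigl(\frac dp\bigr)$ seen in the examples. For operators of Calabi--Yau type
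one can read $e$ off the differential equation.

\begin{theorem}\label{t2}
Suppose that $H$ has rank $w+1$ and is generated by $\omega\in F^w$, annihilated
by an operator $L=\theta^{w+1}+tP_1(\theta)+\dots+t^dP_d(\theta)$ of order
$w+1$. Suppose that the exponents of $L$ are positive at $\infty$ and exceed
$-1$ at each $s\ne0,\infty$. Suppose also that every integer $i\ge0$ smaller
than the largest exponent at such an $s$ is the order of a solution
holomorphic at $s$.

Then Theorem~{\rm\ref{t1}(b)} applies to $\xi=R(\theta)\omega$ with
$\deg R\le m$, and one can take for $e$ the number of exponents of $L$ at
$\infty$ that are at most $1$, counted with multiplicity.
\end{theorem}

For Ramanujan--Sato series the cycle comes from complex multiplication. Let
$t=\pm q+\dots\in\Z[[q]]$ be a Hauptmodul for a group generated by
$\Gamma_0(M)$ and some Atkin--Lehner involutions. For $\Delta\in1+t\Z[t]$
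define $a_n$ by
$$
\frac{q\,dt/dq}{t\sqrt{\Delta(t)}}=\sum_{n=0}^\infty a_nt^n.
$$
Let $\Sigma$ consist of $\infty$, the zeros of $\Delta$, and the values of $t$
at the cusps and elliptic points.

\begin{theorem}\label{t3}
Let $z\notin\Sigma$ be a CM value of $t$ in the open disc of convergence, and
suppose that $\sum a_n(\alpha+\beta n)z^n=1/(2\pi i)$ with $\alpha,\beta$
algebraic. Then Theorems~{\rm\ref{t1}} and~{\rm\ref{t2}} hold for this series,
with $m=1$. Under the hypotheses of Theorem~{\rm\ref{t2}}, congruence
\eqref{main} holds for every $p\nmid6M$ such that $\alpha,\beta\in W$ and the
points of $\Sigma\cup\{z\}$ lie in $\PP^1(W)$ and are distinct modulo $p$.
\end{theorem}

Both split and inert primes are allowed here. For \eqref{Ba} we construct a
cycle on a fourfold from the cubic modular equation.

\begin{theorem}\label{t4}
Formula \eqref{Ba} and congruences \eqref{Ab}, \eqref{Bb} are true. Moreover,
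the sums $S_A(N)$, $S_B(N)$ of the first $N$ terms of \eqref{Aa}, \eqref{Ba}
satisfy
\begin{alignat*}{2}
S_A(pN)&\equiv\biggl(\frac{-15}p\biggr)p\,S_A(N)\pmod{(pN)^2}&\quad&\text{for $p>5$},\\
S_B(pN)&\equiv p^2S_B(N)\pmod{(pN)^3}&&\text{for $p>3$}.
\end{alignat*}
\end{theorem}

Our tool is the Cartier operator, whose use for truncated periods goes back to
B.~Dwork \cite{Dw} and was developed by Beukers and M.~Vlasenko \cite{BV}. The
idea that Hodge theory governs the modulus of a supercongruence is due to
D.~Roberts and F.~Rodriguez Villegas \cite{RRV}, in the hypergeometric setting.

\section{Proofs by the Cartier operator}

\begin{lemma}\label{l1}
We have $H^w_{\rm dR}(X/U)=H\oplus\ker\gamma$ as variations of Hodge structure.
Every irreducible complex subvariation of $H$ has $F^w\ne0$ and rank at least
$w+1$.
\end{lemma}

\begin{proof}
The monodromy is semisimple, and the horizontal endomorphisms form a Hodge
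structure \cite{De,Sch}. The functional $\gamma$ factors through the cohomology
of Milnor fibres of $u_0\dotsb u_w$, so it is a morphism from the limit mixed
Hodge structure at $0$ to $\Q(-w)$. The endomorphisms $\Pi$ with $\gamma\Pi=0$
therefore form a Hodge substructure. The sum of their images, which is
$\ker\gamma$, is a subvariation.

If $\gamma$ is nonzero on a subvariation, the type $(w,w)$ occurs in its limit.
This forces $F^w\ne0$ and a Jordan block of size $w+1$. In particular $\gamma$
kills the imprimitive cohomology. The cup product polarizes the primitive part,
which gives the splitting.
\end{proof}

We use $W$-linear liftings $\varphi$ of Frobenius, by default $\varphi(t)=t^p$.
For $s\in\Sigma$ let $x=t-s$ and $y=t-s^\sigma$ (both are $1/t$ at $\infty$).
Locally there is a second lifting, $\varphi_0(y)=x^p$. A hat denotes $p$-adic
completion. In the situation of Theorem~\ref{t1}(b), call $p$ \emph{good} if
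the following hold.

\begin{enumerate}
\item[(G1)] $p>\max(w,e)$, and the points of $\Sigma\cup\{z\}$ lie in
$\PP^1(W)$ and are distinct modulo $p$.
\item[(G2)] $H$ has a $\theta$-stable self-dual lattice $\cH$ over $U_W$,
defined over $\Z_p$, on which $\gamma$ is integral. The sheaf $\cV$ formed from
$\cH$ is a vector bundle on $\PP^1_W$, and the $F^j$ cut out subbundles of it.
\item[(G3)] $t\xi$ is a section of the integral sheaf $\cF_m(\infty)$. For
$j<e$, the integral sheaf $\cF_j$ is a vector bundle whose reduction has no
nonzero sections.
\item[(G4)] $\widehat\cH$ is an $F$-crystal whose Frobenius satisfies
$$
\Phi(F^j)\subset p^j\widehat\cH,\qquad
\langle\Phi a,\Phi b\rangle=p^w\varphi\langle a,b\rangle,\qquad
\gamma\Phi=p^w\varphi\gamma.
$$
The Frobenius $\Phi_0$ attached to $\varphi_0$ maps sections of order $\ge0$ at
$s^\sigma$ to sections of order $\ge0$ at $s$.
\item[(G5)] The induced map $\phi_z\colon\cH_{z^\sigma}\to\cH_z$ on fibres
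sends $\xi(z)^\sigma$ to $p^m\xi(z)$.
\end{enumerate}

\begin{lemma}\label{l2}
Almost all primes are good. More precisely, suppose that {\rm(G1)} and
{\rm(G2)} hold, that $X$ and the tori extend to a smooth projective model over
$U_{\Z_p}$, and that each $F^j\cH$ lies in the image of $F^j$ of its integral
de Rham cohomology. Then {\rm(G4)} and {\rm(G5)} hold.
\end{lemma}

\begin{proof}
These hypotheses and (G3) hold for almost all $p$ by spreading out. Crystalline
cohomology provides $\Phi$ on the whole of $H^w_{\rm dR}$, compatible with the
cup product and divisible by $p^j$ on $F^j$ for $j<p$ \cite{BO}. Computing
$\iota^*\Phi$ with the lifting $u_i\mapsto u_i^p$ gives
$\gamma\Phi=p^w\varphi\gamma$.

This $F$-isocrystal is overconvergent \cite[Th\'eor\`eme~2.1]{Et}. Its
exponents are rational, and they are $p$-integral because the connection
preserves a lattice. By Christol's transfer theorem \cite{Ch}, the sections of
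order $\ge0$ have a basis on each open residue disc in which $x\,d/dx$ acts by
a constant matrix with eigenvalues in $[0,1)$. In these bases $\Phi_0$ is a
Laurent series converging on an annulus. As $\Phi_0$ is horizontal, $x^k$ can
occur only if $k=p\rho'-\rho$ for two such eigenvalues. Hence $k\ge0$.

Let $\Pi$ be the projector onto $\ker\gamma$. The endomorphism
$\Pi'=\Phi\,(\varphi^*\Pi)\,\Phi^{-1}$ does not depend on the lifting, since
$\Pi$ is horizontal. Compute it with $\varphi_0$, noting that $p^w\Phi_0^{-1}$
is the adjoint of $\Phi_0$. We see that $\Pi'$ has poles of finite order on
$\Sigma$, so its entries are rational functions. As $\gamma\Pi'=0$, its image
lies in $\ker\gamma$. Thus $\Phi$ preserves $\ker\gamma$, and hence $H$. By
self-duality $\cH$ is an orthogonal summand of the integral cohomology modulo
torsion, and (G4) follows.

Finally, average the cycle over its conjugates so that it is defined over $K$.
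Its de Rham class is the crystalline class of its reduction, on which Frobenius
acts by $p^m$ \cite{GM}. This is (G5).
\end{proof}

Let $p$ be good. Put $\cH_s=\cH\otimes W((x))^\wedge$ for $s\in\Sigma$, and
let $\cV_s,\cF_{j,s}\subset\cH_s$ be the $W[[x]]$-modules given by our sheaves.
Every function is uniquely of the form $\sum_{r=0}^{p-1}t^r\varphi(h_r)$; let
$\Lambda$ send it to $h_0$. Similarly, write
\begin{equation}
p^w\eta=\sum_{r=0}^{p-1}t^r\Phi(\eta_r)\label{dec}
\end{equation}
and define the Cartier operator by $\Psi\eta=\eta_0$. Equivalently,
\begin{equation}
\langle b,\Psi\eta\rangle=\Lambda\langle\Phi b,\eta\rangle\quad\text{for all $b$}.\label{adj}
\end{equation}
It maps $\widehat\cH$ to itself and $\cH_s$ to $\cH_{s^\sigma}$, and
$$
\Psi\theta=p\theta\Psi,\qquad \Psi(t^p\eta)=t\Psi\eta,\qquad
\gamma\Psi=\Lambda\gamma.
$$

Let $\cN_s$ and $\widetilde\cN_s$ be the $p$-adic closures in $\cH_s$ of
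$\bigcup_j\cF_{j,s}$ and $\sum_j(p^j/j!)\cF_{j,s}$ respectively. Put
$\widetilde\cH=\sum_{j=0}^wp^jF^{w-j}\widehat\cH$. Both $\widetilde\cN_s$ and
$\widetilde\cH$ are stable under the operators $(p\theta)^k/k!$. Let $\cN$
consist of the $\eta\in\widehat\cH$ lying in every $\cN_s$, and $\widetilde\cN$
of the $\eta\in\widetilde\cH$ lying in every $\widetilde\cN_s$.

\begin{lemma}\label{l3}
We have $\Psi\widehat\cH\subset\widetilde\cH$ and
$\Psi\cN_s\subset\widetilde\cN_{s^\sigma}$. Furthermore,
$\widetilde\cN\subset p^e\cN$.
\end{lemma}

\begin{proof}
Take a local basis $b_i\in F^{h_i}$ adapted to the filtration. The dual basis
satisfies $b_i^*\in F^{w-h_i}$. By \eqref{adj} the coefficient of $b_i^*$ in
$\Psi\eta$ is divisible by $p^{h_i}$. This is the first inclusion.

For the second, define $\Psi_0\colon\cH_s\to\cH_{s^\sigma}$ by
$$
\langle b,\Psi_0\eta\rangle\frac{dt}t
=\operatorname{Tr}\Bigl(\langle\Phi_0b,\eta\rangle\frac{dt}t\Bigr),
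\qquad
\operatorname{Tr}\Bigl(\sum g_nx^n\frac{dx}x\Bigr)=\sum g_{pn}y^n\frac{dy}y.
$$
A section $\eta$ belongs to $\cV_s$ exactly when $\langle b,\eta\rangle\,dt/t$
is holomorphic for all $b$ of order $\ge0$. By (G2) and duality, the sections
of order $\ge0$ have an adapted basis. Repeating the previous argument with
this basis and using (G4), we get
$$
\Psi_0\cV_s\subset\sum_jp^j(\cV_{s^\sigma}\cap F^{w-j})\subset\widetilde\cN_{s^\sigma}.
$$
Now $\Psi$ and $\Psi_0$ are the adjoints of $\Phi$ and $\Phi_0$ for the
nondegenerate pairing $\operatorname{Res}\langle b,\eta\rangle\,dt/t$. (For
$\Psi$, note that $t^r\varphi(h)\,dt/t$ is exact when $0<r<p$.) Put
$\ell=\log(\varphi(t)/\varphi_0(t))$. This lies in $pW[[x]]$ and is zero for
$s=0,\infty$. Taking adjoints in Taylor's formula
$\Phi b=\sum_k(\ell^k/k!)\Phi_0(\theta^kb)$, we obtain
\begin{equation}
\Psi\eta=\sum_{k=0}^\infty\frac{(-p\theta)^k}{k!}\,\Psi_0\bigl((\ell/p)^k\eta\bigr).\label{tay}
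\end{equation}
Hence $\Psi\cV_s\subset\widetilde\cN_{s^\sigma}$. The relation
$\Psi\theta=p\theta\Psi$ extends this to $\cN_s$.

For the last claim, recall that $p^k/k!\in p^jW$ whenever $k\ge j$ and $j<p$.
Suppose that $\eta\in\widetilde\cN$ is divisible by $p^j$, with $j<e$. Then
$\eta\in\cF_{j,s}+p^{j+1}\cH_s$ for each $s$, and
$\eta\in F^{w-j}+p^{j+1}\widehat\cH$. Since $\cF_j$ is a vector bundle,
\begin{equation}
\cF_{j,s}\cap p^k\cH_s=p^k\cF_{j,s}\quad\text{for all $k$}.\label{sat}
\end{equation}
So $\eta/p^j$ reduces to a global section of $\cF_j$ modulo $p$, which is zero
by (G3). By induction $p^e$ divides $\eta$. Finally, $\eta$ lies in the closure
of $\cF_{e-1,s}+p^e\cN_s$, and \eqref{sat} gives $\eta/p^e\in\cN_s$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t1}}]
The periods of a de Rham cycle class of codimension $m$ lie in $(2\pi i)^m\Q$.
This gives (a).

We prove (b) for every good $p$. Put $\varepsilon=z^p/z^\sigma\in1+pW$ and
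$$
\Theta=\sum_{i=1}^p(t/z)^i\xi,\qquad
\Xi=\varepsilon^\theta\Psi\Theta-p^m\frac t{z^\sigma}\,\xi^\sigma,
$$
where $\varepsilon^\theta=\sum_k(\theta\log\varepsilon)^k/k!$ is parallel
transport from $\varepsilon t$ to $t$. By (G3), $\Theta$ lies in $\cN_s$ for
finite $s$ and in $t^p\cN_\infty$ at infinity. Lemma~\ref{l3} and (G3) then
show that $\Xi$ lies in $\widetilde\cH$, in $\widetilde\cN_s$ for finite $s$,
and in $t\widetilde\cN_\infty$.

We claim that $\Xi(z^\sigma)=0$. In the notation of \eqref{dec} we have
$\Psi\Theta=tz^{-p}\sum_rz^r\xi_r$, whence $(\Phi\Psi\Theta)(z)=p^w\xi(z)$.
The map $\phi_z$ is defined by
$\phi_z((\varepsilon^\theta b)(z^\sigma))=(\Phi b)(z)$. Therefore
$$
(\varepsilon^\theta\Psi\Theta)(z^\sigma)=p^w\phi_z^{-1}\xi(z)=p^m\xi(z)^\sigma
$$
by (G5), as claimed. Since $\widetilde\cH$ is a projective module, we may divide:
$$
\Upsilon=\frac\Xi{1-t/z^\sigma}\in\widetilde\cN.
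$$

The coefficient of $t^n$ in $\gamma(\Theta)$ is $z^{-n}(S(n)-S(n-p))$. Hence
$$
\gamma(\varepsilon^\theta\Psi\Theta)=\sum_{N\ge1}\bigl(S(pN)-S(pN-p)\bigr)(t/z^\sigma)^N.
$$
Division by $1-t/z^\sigma$ forms partial sums, so
\begin{equation}
\gamma(\Upsilon)=\sum_{N\ge1}\bigl(S(pN)-p^mS(N)^\sigma\bigr)(t/z^\sigma)^N.\label{ups}
\end{equation}
By Lemma~\ref{l3}, $\Upsilon\in p^e\cN$ and $\Psi\cN\subset p^e\cN$. Thus
$\Lambda^k\gamma(\Upsilon)=\gamma(\Psi^k\Upsilon)$ is divisible by $p^{e(k+1)}$
for every $k\ge0$. This is \eqref{main}.

For (c) we form the same $\Upsilon\in\widehat\cH$, without using (G3). Let
$\Sigma'=\Sigma\setminus\{0\}$. For large $p$ we have $\xi\in x^{-p}\cV_s$ at
each $s\in\Sigma'$, and $\Psi_0(x^{-p}\eta)=y^{-1}\Psi_0\eta$. Modulo $p^r$,
only the terms with $k<r$ survive in \eqref{tay} and in $\varepsilon^\theta$.
So $\Upsilon$ reduces modulo $p^r$ to a global section of $\cV(k_0\Sigma')$,
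where $k_0$ does not depend on $p$. For almost all $p$ such a section lifts to
characteristic zero.

The space $V_0=\gamma H^0(\PP^1_\Q,\cV(k_0\Sigma'))\subset t\Q[[t]]$ has finite
dimension. The series $\sum S(N)(t/z)^N=\gamma(t\xi/(z-t))$ is not in
$V_0\otimes K$, because $\gamma$ is injective and $\xi(z)\ne0$. Choose a finite
rational combination of coefficients that vanishes on $V_0$ but not on this
series, and apply it to \eqref{ups}.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t2}}]
For $j\le w$ let $\cG_j$ be the $\cO$-span of $\omega,\dots,\theta^j\omega$.
Transversality gives $\cG_j\subset F^{w-j}$. The ranks of $F^{w-j}$ and
$F^{j+1}$ add up to $w+1$, so $\cG_j=F^{w-j}$ generically.

Let $s\ne0,\infty$, and let $P\omega$ have order $>-1$ at $s$, where $P$ has
order at most $w$. Write $P=x^{-k}Q(\theta_x)+\dotsb$ in increasing powers of
$x$, with $\theta_x=x\,d/dx$ and $Q\ne0$. The section $x^kP\omega$ has order
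$>k-1$. A polynomial in $\theta_x$ with all roots $>k-1$ raises this order as
far as we like, and then its product with $Q$ is divisible by the indicial
polynomial. Hence:
\begin{equation}
\text{every exponent $\le k-1$ is a root of $Q$, with its multiplicity.}\label{root}
\end{equation}
As $\deg Q\le w$, some exponent exceeds $k-1$. By hypothesis there are
holomorphic solutions of orders $0,\dots,k-1$. The operator $P$ maps them to
holomorphic functions, and it does the same to all multiples of $x^k$. So $P$
preserves holomorphic functions, which means that it has holomorphic
coefficients. Since $\ord_s\omega>-1$, we conclude that $\cF_j=\cG_j$ away from
$0$ and $\infty$.

At $0$ and $\infty$ the condition is $\ord>0$, so \eqref{root} holds with $k$
in place of $k-1$. It gives $\cF_j=t\cG_j$ near $0$, and $\cF_j=\cG_j$ near
$\infty$ for $j<e$. Thus $\cF_j\simeq\cO(-1)^{j+1}$ for $j<e$, which proves
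\eqref{e}. Clearly $tR(\theta)\omega$ is a section of $\cF_m(\infty)$.
\end{proof}

\begin{remark}\label{r1}
If the $\theta^i\omega$ form a basis of $\cH$ and $R$ is integral, this
description of $\cF_j$ holds over $W$. Condition (G3) is then automatic.
\end{remark}

\begin{proof}[Proof of Theorem~{\rm\ref{t3}}]
Let $Y$ be the compact modular curve of level $\Gamma_0(M)$ with an auxiliary
full level structure prime to $pM$. It is a Galois cover of the $t$-line. Let
an Atkin--Lehner isogeny of degree $d$ act on $\operatorname{Sym}^2H^1_{\rm dR}$
of the universal curve by $d^{-1}$ times its symmetric square. The bundle then
descends to $U$. Take for $H$ its twist by $\Delta^{-1/2}$, and for $\omega$
the section corresponding to $dt/(t\sqrt\Delta)$ under the Kodaira--Spencer
isomorphism. On the Tate curve, with its standard basis
$\omega_{\rm can},\eta_{\rm can}$, let $\gamma$ be the coefficient of
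$\omega_{\rm can}^2$. Then $\gamma(\omega)=\sum a_nt^n$, and $\gamma$ is
injective since $H$ is irreducible.

Let $E$ be the CM curve over $z$. The graph of a nonzero endomorphism of trace
zero gives a class $c\in F^1H_z$. No rational line in $H_1(E)$ is stable under
this endomorphism, so $\gamma(c)\in(2\pi i)^{-1}\Q^\times$. By Schneider's
theorem, a nonzero period of $E$ and its quasi-period are linearly independent
over $\overline\Q$. So $\gamma$ is injective on $F^1H_z$ over $\overline\Q$.
Hence $\xi=(\alpha+\beta\theta)\omega$ is a rational multiple of $c$ at $z$.

It remains to check (G2)--(G5), since the preceding proofs use nothing else.
For $p\nmid6M$ the curve $Y$ is smooth over $\Z_p$. The $q$-expansion of $t$
shows that $t$ is a coordinate on its quotient over $\Z_p$. When $\Sigma$ stays
distinct modulo $p$, the cover, with $\sqrt\Delta$ adjoined, is \'etale over
$U_W$ and tame along $\Sigma$. On the cover we have the logarithmic
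$F$-crystal $\operatorname{Sym}^2H^1_{\rm dR}$, filtered by subbundles, with
$\Phi\omega_{\rm can}=p\omega_{\rm can}$ and $\Phi\eta_{\rm can}=\eta_{\rm can}$
for $q\mapsto q^p$ \cite[Appendices 1, 2]{Ka}. Taking invariants gives (G2) and
(G4). The endomorphism gives (G5). The Kodaira--Spencer map is an isomorphism
over $\Z_p$, so Remark~\ref{r1} gives (G3) under the hypotheses of
Theorem~\ref{t2}. Without them, (G3) holds for almost all $p$ in case (b).
\end{proof}

\section{The two conjectures}

\begin{proof}[Proof of Theorem~{\rm\ref{t4}}]
The series \eqref{Aa} has level $10$, with $\Delta=(1+4t)(1-16t)$ and
$\Sigma=\{0,-\frac14,\frac1{16},\infty\}$, and $\frac1{36}$ is a CM value
\cite{Co}. Its operator is
$$
\theta^3-2t(2\theta+1)(3\theta^2+3\theta+1)-4t^2(\theta+1)(4\theta+3)(4\theta+5).
$$
The zeros of $\Delta$ are elliptic points, with exponents $0,\frac12,1$. The
exponents at $\infty$ are $\frac34,1,\frac54$. Theorem~\ref{t3} therefore
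applies with $e=2$ to all $p>5$. For $p=5$ the sum in \eqref{Ab} is
$1+10+22+22+20\equiv0\pmod{25}$.

The generating series of $B_n$ is annihilated by
$$
L=\theta^5-32t(2\theta+1)^3(2\theta^2+2\theta+1)
+2^{12}t^2(\theta+1)(2\theta+1)^2(2\theta+3)^2.
$$
Here $\Sigma=\{0,\frac1{256},\infty\}$. The exponents are $0,1,1,1,2$ at
$\frac1{256}$ and $\frac12,\frac12,1,\frac32,\frac32$ at $\infty$. The leading
coefficient $(1-256t)^2$ has a double zero. By Perron's theorem there are thus
at least $5-2$ independent holomorphic solutions there, necessarily of orders
$0,1,2$. So $L$ satisfies the conditions of Theorem~\ref{t2}, with $e=3$.
Lemma~\ref{l4} below supplies the family, Lemma~\ref{l5} the cycle, and
Lemma~\ref{l6} shows that every $p>3$ is good. For $p=3$ the sum in \eqref{Bb}
is $1+26+9\equiv9\pmod{27}$.

Lemma~\ref{l5} also shows that the sum of \eqref{Ba} lies in $(8/\pi^2)\Z$.
From $\binom{2k}k^2\le16^k/(3k+1)$ we get $B_n/256^n\le\frac9{128}$ for
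$n\ge2$. Hence the sum lies between $2.5$ and $4$, and it equals $32/\pi^2$.
\end{proof}

Let $E_\kappa$ be the elliptic curve $y^2=(1-x)(1-\kappa^2/x)$, with
$\omega_\kappa=dx/(xy)$. Put $G(x)={}_2F_1(\frac12,\frac12;1;x)$. The periods
of $\omega_\kappa/(2\pi i)$ form the lattice
$\Z G(\kappa^2)+\Z iG(1-\kappa^2)$. They are annihilated by
$$
D_\kappa=\theta_\kappa^2-\kappa^2(\theta_\kappa+1)^2
=\theta_\kappa(1-\kappa^2)\theta_\kappa-\kappa^2.
$$
From now on $r=\kappa\lambda$. Let $X_t^\circ$ be the family
$E_\kappa\times E_\lambda$ over the surface
$$
T_t\colon\quad v^2=1-\frac{64t(1+r)^2}r,\qquad \kappa,\lambda\ne0,\pm1,\quad v\ne0,
$$
and put
$$
\Omega=\omega_\kappa\,\omega_\lambda\frac{d\kappa}\kappa\frac{d\lambda}\lambda,
\qquad \omega=\frac{1-r}v\,\Omega.
$$
There are two involutions. One changes the signs of $\kappa$ and $\lambda$. The
other, $j$, inverts them, acting on $E_\kappa$ by
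$(x,y)\mapsto(x/\kappa^2,y/\kappa)$ and likewise on $E_\lambda$. We have
$j^*\Omega=r\Omega$.

Blow up $(0,\infty)$ and $(\infty,0)$ in $\PP^1\times\PP^1$. The removed curves
then have normal crossings relative to $U$ over $\Z[\frac12]$, and the curves
$E_\kappa$ are semistable. Toroidal resolution thus gives a smooth projective
compactification $X\to U$ over $\Z[\frac12]$, to which both involutions extend.
The $x$-coordinates $u_1^2,u_3^2$, together with $\kappa=u_1u_2$,
$\lambda=u_3u_4$ and $t=u_0r$, define a vanishing torus over $\Z[\frac12]$. Let
$\gamma_0$ be its functional, scaled to be the constant term in the
$x$-coordinates, $\kappa$ and $\lambda$. We take
$\gamma=\frac12(\gamma_0-\gamma_0j^*)$.

\begin{lemma}\label{l4}
We have $\gamma(\omega)=\sum B_nt^n$. The connection $H$ has rank $5$ and is
generated by $\omega$.
\end{lemma}

\begin{proof}
Let $Y(r)=\sum_k\binom{2k}k^4(r/16)^{2k}$ and $\psi_n=(1-r)(1+r)^{2n}r^{-n}$,
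and let $d_n$ be the constant term of $Y\psi_n$. Then
$\gamma(\omega)=\sum\binom{2n}nd_n(16t)^n$. The operator
$L_4=\theta_r^4-r^2(\theta_r+1)^4$ is self-adjoint for $dr/r$ and kills $Y$.
Moreover,
$$
L_4\frac{(1+r)^{2n+1}}{r^{n+1}}
=(n+1)^4\psi_{n+1}-(2n+1)^2(2n^2+2n+1)\psi_n+4n^2(4n^2-1)\psi_{n-1}.
$$
So $\beta_n=d_n/\binom{2n}n$ satisfies $\beta_0=1$ and
$$
(n+1)^3\beta_{n+1}=\tfrac12(2n+1)(2n^2+2n+1)\beta_n-n^3\beta_{n-1}.
$$
This is the recurrence for the coefficients of $G^2$, which proves the first
claim.

The holomorphic $4$-forms on $X_t$ are the square-integrable ones on
$X_t^\circ$. Now $\int|\omega_\kappa|^2$ grows logarithmically at
$\kappa=0,\pm1$ and behaves like $|\kappa|^{-2}\log|\kappa|$ at $\infty$. So
these forms lie in the span of $\Omega/v$ times $1,\kappa,\lambda,r$. The
involutions act on $1\pm r$ and $\kappa\pm\lambda$ by four distinct characters.
They act on $\gamma$, and hence on $H$, by the character of $\omega$. So
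$F^4H$ is spanned by $\omega$. By Lemma~\ref{l1}, $H$ is irreducible of rank at
least $5$. Finally, $\gamma(L\omega)=0$ gives $L\omega=0$.
\end{proof}

The next computation is modelled on the derivation of inhomogeneous
Picard--Fuchs equations for normal functions, as in \cite{MW}.

\begin{lemma}\label{l5}
Let $z=2^{-10}$ and $\xi=(6\theta+1)^2\omega$. There is an integral cycle $Z$
on $X_z$ such that $\xi(z)$ is the component in $H$ of the class of $32Z$.
\end{lemma}

\begin{proof}
Let $h=h_\pm$ be the two solutions of $r=-h(1+2h)/(2+h)$, so that
$h_++h_-=-(1+r)/2$ and $h_+h_-=r$. Put $s_\pm=h^3(2+h)/(1+2h)$ and
$Q=1+4h+h^2$. On $T_z$ we have
$$
v^2=-\frac{r^2-14r+1}{16r}=-\frac{Q^2}{4r(2+h)^2}.
$$
Let $C\subset T_z$ be the curve $(\kappa^2-s_+)(\kappa^2-s_-)=0$. On $C$,
$$
\lambda^{-2}=\frac{h(2+h)^3}{(1+2h)^3},\qquad
\frac{d\log\kappa}{d\log r}=\frac{3(1+h)^2}{2Q},\qquad
\frac{d\log\lambda}{d\log r}=-\frac{(1-h)^2}{2Q},
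$$
and the function $\mu=hQ/(2rv)$ satisfies $\mu^2=(1+2h)^2\lambda^{-2}$. The
cubic modular equation \cite[Ch.~19]{Be} says that, for small $h>0$,
$$
G(\lambda^{-2})=(1+2h)G(\kappa^2),\qquad
3G(1-\lambda^{-2})=(1+2h)G(1-\kappa^2).
$$
Thus multiplication of periods by $\mu$ defines an isogeny
$E_\kappa\to E_\lambda$ of degree $3$ over $C$. Up to sign, $Z$ will be the
closure of the union of its graphs.

For solutions $f,\tilde f$ of $D_\kappa$, the Wronskian
$[f,\tilde f]=(1-\kappa^2)(f\theta_\kappa\tilde f-\tilde f\theta_\kappa f)$ is
constant. Near a general point of $C$ choose solutions with $[f_1,f_2]=1$. Let
$g_i$ be the solutions of $D_\lambda$ equal to $\mu f_i$ on $C$. The function
$u=f_1(\kappa)g_2(\lambda)-f_2(\kappa)g_1(\lambda)$ vanishes on $C$, where
$$
(1-\kappa^2)\theta_\kappa u=-\mu,\qquad (1-\lambda^2)\theta_\lambda u=3/\mu.
$$
The second formula follows from the first and from $du|_C=0$. Consequently,
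$D_\kappa$ and $D_\lambda$ applied to $u\log(\kappa^2-s_\pm)$ have simple poles
along $C$, with the same polar parts as, respectively,
$$
\phi_1=\sum_\pm\frac{h(1-h)^2}{2rv}\,\frac{\kappa^2}{\kappa^2-s_\pm},\qquad
\phi_2=-\sum_\pm\frac{9h^3(1+h)^2}{2rv(2+h)^2}\,\frac1{\kappa^2-s_\pm}.
$$
The two operators commute, so $\Gamma=D_\lambda\phi_1-D_\kappa\phi_2$ has no
pole on $C$. For fixed $r$ and $v$ it is a rational function of $\kappa^2$,
bounded at $0$ and $\infty$. It therefore equals its value at $\kappa=\infty$:
$$
\Gamma=\theta_r^2\,\frac{-9+29r+5r^2-r^3}{16rv}
+(\theta_r-1)^2\,\frac{1-5r-29r^2+9r^3}{16rv}.
$$
Carrying out the differentiation, we find
\begin{equation}
-8\Gamma=(1-r)\Bigl(\frac4v-\frac{30}{v^3}+\frac{27}{v^5}\Bigr)
=(6\theta+1)^2\frac{1-r}v\bigg|_{t=z}.\label{key}
\end{equation}

For a product of solutions $P=f(\kappa)g(\lambda)$, Green's formula gives
$$
P\,\Gamma\,\frac{d\kappa}\kappa\wedge\frac{d\lambda}\lambda=-d\chi,
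$$
where
$$
\chi=(1-\lambda^2)(P\theta_\lambda\phi_1-\phi_1\theta_\lambda P)\frac{d\kappa}\kappa
+(1-\kappa^2)(P\theta_\kappa\phi_2-\phi_2\theta_\kappa P)\frac{d\lambda}\lambda.
$$
Write $g=\mu\tilde f$ on $C$, and let $\theta_C$ be $d/d\log\kappa$ along $C$.
The residue of $\chi$ along $C$, computed with $\kappa$ fixed, is
$$
(1-\kappa^2)\Bigl(\theta_C\frac{3P}\mu-\frac6\mu\theta_\kappa P\Bigr)=3[f,\tilde f].
$$
Legendre's relation reads $[G(\kappa^2),iG(1-\kappa^2)]=-2i/\pi$. So if $f,g$
are the normalized periods of two $1$-cycles, the residue is, up to a fixed
sign, $2i/\pi$ times the intersection number of their product with the graph of
the isogeny.

Consider a $4$-cycle $\mathfrak c$ obtained from a compact $2$-cycle on $T_z$
with coefficients in $H_1(E_\kappa)\otimes H_1(E_\lambda)$, placed transversally
to $C$. Stokes' theorem and \eqref{key} give
$$
\frac1{(2\pi i)^4}\int_{\mathfrak c}\xi(z)=\pm\frac8{\pi^2}\,(\mathfrak c\cdot Z).
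$$
The surfaces $T_t$ form a fibre bundle over $U$, so all continuations of our two
tori are cycles of this kind. For the right sign of $Z$, they all annihilate
the difference between $\xi(z)$ and the class of $32Z$. This difference
therefore lies in the fibre of $\ker\gamma$.
\end{proof}

\begin{lemma}\label{l6}
Every $p>3$ is good for $\xi$ and $z$.
\end{lemma}

\begin{proof}
Condition (G1) holds because $1-256z=\frac34$. Let $\cH$ be spanned by
$\omega,\dots,\theta^4\omega$; each $\theta^i\omega$ lies in $F^{4-i}$ of the
integral cohomology. Their Gram matrix is antitriangular, with antidiagonal
entries $\pm\langle\omega,\theta^4\omega\rangle$. This function is a rational
constant $c$ times a power of $1-256t$.

To find $c$, let $\tau=-\log|t|\to\infty$. The nilpotent orbit theorem gives
$\int_{X_t}|\omega\wedge\overline\omega|\sim|c|(4\pi\tau)^4/4!$. To compute
the integral directly, put $a=-\log|\kappa|$ and $b=-\log|\lambda|$. Then
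$\int|\omega_\kappa\wedge\overline\omega_\kappa|=16\pi a+O(1)$ as $a\to\infty$.
Up to $O(\tau^3)$, the integral comes from the two sheets over the region
$a,b>0$, $a+b<\tau$ and from their images under $j$. It is therefore asymptotic
to $4(16\pi)^2(4\pi)^2\tau^4/4!$. Hence $|c|=64$, and $\cH$ is self-dual.

It remains to give adapted bases of $\cV$. At $0$ take $t\theta^i\omega$. At
$\infty$, the argument for \eqref{root} gives the basis
$$
\omega,\quad\theta\omega,\quad\theta^2\omega,\quad
t(\theta+1)(2\theta+1)^2\omega,\quad t\theta(\theta+1)(2\theta+1)^2\omega.
$$
At $\frac1{256}$, with $\omega'=d\omega/dx$, take
$$
\omega,\quad\omega',\quad\theta_x\omega',\quad\theta_x^2\omega',\quad x^{-1}\theta_x^3\omega'.
$$
These have order $\ge0$, since three holomorphic solutions leave no room for
$\log^3x$. They form a basis because the determinant of their periods has order
$(0+1+1+1+2)-5=0$. All three bases are triangular in the $\theta^i\omega$, with
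diagonal entries that are units times powers of $x$. This proves (G2).
Remark~\ref{r1} and Lemma~\ref{l2} give the remaining conditions.
\end{proof}

\section{Further examples and conclusion}

For the familiar sequences of order three, Theorem~\ref{t2} gives the following
values of $e$.

\medskip
\begin{center}
\begin{tabular}{l|c|c}
sequence & exponents at $\infty$ & $e$\\ \hline
$(\frac12)_n(s)_n(1-s)_n/n!^3$, $s=\frac12,\frac13,\frac14,\frac16$ & $s,\frac12,1-s$ & $3$\\[2pt]
Ap\'ery, Domb, Almkvist--Zudilin & $1,1,1$ & $3$\\[2pt]
Cooper's $s_7$ & $\frac23,1,\frac43$ & $2$\\[2pt]
Cooper's $s_{10}$ (our $A_n$) and $s_{18}$ & $\frac34,1,\frac54$ & $2$\\[2pt]
$\binom{2n}n$ times one of Zagier's six sequences & $\frac12,1,\frac32$ & $2$
\end{tabular}
\end{center}
\medskip

\noindent
The last three rows agree with the cases in which Beukers \cite{Bk} observed
experimentally that the modulus of his functional congruence drops to $p^2$.

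Zudilin \cite[Remark~2]{Z1} remarked on the powers of $p$ missing from
\eqref{Ab} and \eqref{Bb}. In our proof they are lost to the exponents greater
than $1$, and \eqref{ups} shows how to restore them. For \eqref{Aa} we have
$\cF_2\simeq\cO(-1)^2\oplus\cO$, with sections spanned by
$t(\theta+1)(4\theta+3)\omega$. By the proof of Lemma~\ref{l3}, $\Upsilon/p^2$
reduces to a multiple of this section. So for $p>5$ there is a constant $C_p$
with
$$
S_A(pN)-\biggl(\frac{-15}p\biggr)p\,S_A(N)
\equiv C_p\,p^2\,\frac{N(4N-1)A_{N-1}}{36^N}\pmod{p^3}.
$$
Eliminating $C_p$ between $N=1$ and $N=2$ gives
$$
54\,S_A(2p)-14\,S_A(p)\equiv55\biggl(\frac{-15}p\biggr)p\pmod{p^3}
\quad\text{for $p>5$}.
$$
Some correction is needed, since $S_A(7)\equiv140\pmod{7^3}$.

Theorem~\ref{t1} explains the analogy between series and supercongruences
whenever a cycle is present: the series expresses the rationality of its
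Betti class, and the congruence expresses the action of Frobenius on its
crystalline class. The theorem does not produce the cycle from a numerical
identity. In general that step is a case of Grothendieck's period conjecture,
which we do not address.

\begin{thebibliography}{99}

\bibitem{BRSTT} A.~Babei, M.~Roy, H.~Swisher, B.~Tobin and F.-T.~Tu,
\emph{Supercongruences arising from Ramanujan--Sato series}, arXiv:2408.08844.

\bibitem{Be} B.\,C.~Berndt, \emph{Ramanujan's notebooks, Part III}, Springer, 1991.

\bibitem{BO} P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology},
Princeton Univ. Press, 1978.

\bibitem{Bk} F.~Beukers, \emph{Supercongruences using modular forms}, arXiv:2403.03301.

\bibitem{BV} F.~Beukers and M.~Vlasenko, \emph{Dwork crystals III: from excellent
Frobenius lifts towards supercongruences}, Int. Math. Res. Not. (2023), 20433--20483.

\bibitem{CDLNS} S.~Chisholm, A.~Deines, L.~Long, G.~Nebe and H.~Swisher,
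\emph{$p$-adic analogues of Ramanujan type formulas for $1/\pi$}, Mathematics
\textbf{1} (2013), 9--30.

\bibitem{Ch} G.~Christol, \emph{Un th\'eor\`eme de transfert pour les disques
singuliers r\'eguliers}, Ast\'erisque \textbf{119--120} (1984), 151--168.

\bibitem{Co} S.~Cooper, \emph{Level $10$ analogues of Ramanujan's series for
$1/\pi$}, J. Ramanujan Math. Soc. \textbf{27} (2012), 59--76.

\bibitem{De} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie},
Progr. Math. \textbf{67}, Birkh\"auser, 1987, 1--19.

\bibitem{DPVZ} L.~Demb\'el\'e, A.~Panchishkin, J.~Voight and W.~Zudilin,
\emph{Special hypergeometric motives and their $L$-functions: Asai recognition},
Exp. Math. \textbf{31} (2022), 1278--1290.

\bibitem{Dw} B.~Dwork, \emph{$p$-adic cycles}, Publ. Math. IH\'ES \textbf{37}
(1969), 27--115.

\bibitem{Et} J.-Y.~\'Etesse, \emph{Images directes III: $F$-isocristaux
surconvergents}, arXiv:0910.4435.

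\bibitem{GM} H.~Gillet and W.~Messing, \emph{Cycle classes and Riemann--Roch for
crystalline cohomology}, Duke Math. J. \textbf{55} (1987), 501--538.

\bibitem{Gu} J.~Guillera, \emph{Heuristic derivation of Zudilin's
supercongruences for rational Ramanujan series}, arXiv:2312.16827.

\bibitem{Ka} N.\,M.~Katz, \emph{$p$-adic properties of modular schemes and modular
forms}, Lecture Notes in Math. \textbf{350}, Springer, 1973, 69--190.

\bibitem{Liu} J.-C.~Liu, \emph{A $p$-adic analogue of Chan and Verrill's formula
for $1/\pi$}, arXiv:2008.06675.

\bibitem{MW} D.\,R.~Morrison and J.~Walcher, \emph{D-branes and normal functions},
Adv. Theor. Math. Phys. \textbf{13} (2009), 553--598.

\bibitem{RRV} D.\,P.~Roberts and F.~Rodriguez Villegas, \emph{Hypergeometric
supercongruences}, 2017 MATRIX Annals, Springer, 2019, 435--439.

\bibitem{Sch} W.~Schmid, \emph{Variation of Hodge structure: the singularities of
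the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem{VH} L.~Van Hamme, \emph{Some conjectures concerning partial sums of
generalized hypergeometric series}, Lecture Notes in Pure and Appl. Math.
\textbf{192}, Dekker, 1997, 223--236.

\bibitem{Z1} W.~Zudilin, \emph{Ramanujan-type supercongruences}, J. Number Theory
\textbf{129} (2009), 1848--1857; arXiv:0805.2788.

\bibitem{Z2} W.~Zudilin, \emph{Ramanujan-type formulae for $1/\pi$: a second
wind?}, arXiv:0712.1332.

\end{thebibliography}

\end{document}
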